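\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[teo]{Example}

\newcommand{\Zz}{\mathbb Z}
\newcommand{\Nn}{\mathbb N}
\newcommand{\Cc}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\HG}{\mathcal H}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\FMat}{FMat}

\title[Superrigidity of algebraic crossed products]{Superrigidity of algebraic crossed products of Cantor minimal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a free minimal action of $\Zz^d$ on the Cantor set $X$ and a field $k$ of characteristic zero, the ring $C(X,k)\rtimes\Zz^d$ is proved to determine the dynamics. Any ample Hausdorff groupoid whose algebra is Morita equivalent to this ring is equivalent to the transformation groupoid, and any isomorphism onto a groupoid algebra preserves the diagonal up to an inner automorphism. This covers crossed products by partial actions of arbitrary groups. In particular, two minimal homeomorphisms of $X$ have isomorphic algebraic crossed products exactly when they are flip conjugate. It is also shown that a non-trivial twisting cannot be removed by passing to a Morita equivalent groupoid algebra.
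\end{abstract}

\maketitle

\section{Introduction}

The $C^*$-crossed product of a dynamical system usually retains only a small part of the dynamics. By the theorem of Giordano, Putnam and Skau \cite{GPS}, two minimal homeomorphisms of the Cantor set $X$ give isomorphic $C^*$-algebras exactly when they are strongly orbit equivalent, and the class of the dyadic odometer already contains systems of every entropy \cite{BH}. To recover the homeomorphism up to flip conjugacy, that is, up to conjugacy and passage to the inverse, one has to specify the subalgebra $C(X)$ as well. Phillips \cite{Ph} asked, for minimal diffeomorphisms and their smooth crossed products, whether a natural dense subalgebra remembers more than its completion.

On the algebraic side, Dokuchaev, Exel and Sim\'on \cite{DES}, following \cite{E} and \cite{DE}, introduced crossed products by twisted partial actions and showed that a large class of graded algebras are stably isomorphic to such crossed products. Their existence theorem leads to a uniqueness question: once the grading is forgotten, how much of the action and of the twisting is determined by the ring, or by its stabilization?

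We consider this question when the coefficient algebra consists of the locally constant functions on a totally disconnected space. The untwisted partial crossed products are then algebras of ample groupoids \cite{S1}, \cite{BG}, for which there are several reconstruction theorems. These use more than the ring structure. In \cite{ABHS}, \cite{CR}, \cite{S4} and \cite{A+} the isomorphism has to preserve the \emph{diagonal}, the subalgebra of functions on the unit space. In \cite{Ri} it has to be a $*$-isomorphism over $\Zz$. The recent classification of Leavitt path algebras by Bilich and Dor-On \cite{BD} keeps the grading, the ungraded problem being the algebraic Kirchberg--Phillips question (see \cite{CH}). For Cantor minimal systems the bare ring is known to detect $K$-theory and, in the case of a subshift, the growth of the complexity function \cite{N}. We know of no earlier result which recovers a general Cantor minimal system from the ring.

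The purpose of this article is to show that for free minimal actions of $\Zz^d$, in characteristic zero, no additional structure is needed. Let $A=C(X,k)\rtimes_\Theta\Zz^d$ be a possibly twisted crossed product by such an action, and let $\HG$ be an \emph{arbitrary} ample Hausdorff groupoid. Theorem~\ref{main} says that the algebra of $\HG$ is Morita equivalent to $A$ if and only if the twisting is a coboundary and $\HG$ is equivalent to the transformation groupoid. Theorem~\ref{iso} says that an isomorphism of $A$ onto the algebra of $\HG$ carries the diagonal to a conjugate of the diagonal. Thus the rings $C(X,k)\rtimes\Zz^d$ are classified by continuous orbit equivalence, and for $d=1$ by flip conjugacy (Corollary~\ref{flip}).

The proof follows one module through the Morita equivalence, namely the diagonal $B$ of $\HG$, on which $\HG$ acts by translations. Our starting point is that the top homology of $\Zz^d$ is the functor of invariants, a form of Poincar\'e duality which was put to a similar use by Strebel \cite{St}. In Section~\ref{sec:bimod} we show that a simple module with non-zero top $\Tor$ is the module of sections of a vector bundle. It follows, in Section~\ref{sec:der}, that $B$ becomes a vector bundle over $X$. Comparing its infinitesimal deformations on the two sides, we find that the derivations given by the grading of $A$ come from cocycles on $\HG$, up to locally inner terms. In Section~\ref{sec:fund} these cocycles and Kaplansky's positivity theorem transfer Poincar\'e duality from $\Zz^d$ to $\HG$.

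Next we twist our module by the generic character of $\Zz^d$ and carry it back to $\HG$. By duality the result is again a vector bundle. The main difficulty, dealt with in Section~\ref{sec:cocycle}, is to show that its rank is still one. This is done by a Taylor expansion with respect to a connection, and it produces a cocycle $\HG\to\Zz^d$. The skew product by this cocycle is identified with the required equivalence in Section~\ref{sec:stable}, and isomorphisms are treated in Section~\ref{sec:iso}.

The examples of Section~\ref{sec:ex} show that the results fail for free minimal actions of metabelian groups, and that one cannot allow an arbitrary twisting on the side of $\HG$. The characteristic is used in an essential way in the proofs, and we leave the case of positive characteristic open.

\section{Some bimodules related to crossed products}\label{sec:bimod}

Throughout, $k$ is a field of characteristic zero and $\otimes=\otimes_k$. We write $C(Y,T)$ for the set of locally constant maps $Y\to T$, and $C_c$ for those with compact support.

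Let $G$ be the free abelian group on $t_1,\dots,t_d$, $d\ge1$, with elements $g=t_1^{g_1}\cdots t_d^{g_d}$. Fix a free minimal action of $G$ on the Cantor set $X$, with transformation groupoid $\G$. Put $D=C(X,k)$ and $\theta_g(f)(x)=f(g^{-1}x)$. A normalized $2$-cocycle $w_{g,h}\in D^\times$ gives a twisted action $\Theta=(\theta,w)$ as in \cite[Definition 2.1]{DES}, whose crossed product is
$$A=D\rtimes_\Theta G=\bigoplus_{g\in G}Du_g,\qquad u_gf=\theta_g(f)u_g,\qquad u_gu_h=w_{g,h}u_{gh}.$$
By freeness and compactness,
\begin{equation}\label{free}
\sum_{f\in D}D\,(\theta_g(f)-f)=D\qquad\text{for all } g\ne1.
\end{equation}
As is well known, freeness and minimality imply that $A$ is simple with centre $k$.

Let $\HG$ be an ample Hausdorff groupoid with unit space $Y$ and range and source maps $r,s$. Its (Steinberg) algebra $S=k\HG$ is $C_c(\HG,k)$ with the convolution product \cite{S1}. It is spanned by the characteristic functions $1_V$ of the compact open bisections $V$. It is simple exactly when $\HG$ is minimal and effective, the latter meaning that the interior of the isotropy is $Y$; if moreover $Y$ is compact, its centre is $k$ \cite{S3}. Until Theorem~\ref{main} we assume that $Y$ is compact and that $\HG$ is minimal and effective, and we put $B=C(Y,k)\subseteq S$.

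We regard modules as sheaves \cite{S2}. The stalk of a $B$-module $N$ at $y$ is $N_y=\varinjlim_{U\ni y}1_UN$, where $U$ is clopen. Taking stalks is exact and commutes with $\otimes_B$. An equality of germs at $y$ holds near $y$, and an element lies in a submodule as soon as all its germs do. If $N$ is an $S$-module, each $h\in\HG$ gives an isomorphism $N_{s(h)}\to N_{r(h)}$.

The algebra $B$ is a left $S$-module by $1_V\cdot f=1_Vf1_{V^{-1}}$, and a right one by $f\cdot1_V=1_{V^{-1}}f1_V$. By minimality, for every field $F\supseteq k$ the $S\otimes F$-module $C(Y,F)$ is simple, on either side, with endomorphism ring $F$. For a left $S$-module $N$ we identify $\Hom_S(B,N)$ with the set $N^{\HG}$ of those $n\in N$ for which $h\,n_{s(h)}=n_{r(h)}$ for all $h$.

For an $S$-bimodule $L$ set $L_B=L/[B,L]$. This is a left $S$-module, with $1_V$ acting by $l\mapsto1_Vl1_{V^{-1}}$. Similarly, for an $A$-bimodule $L$, the group $G$ acts on $L_D=L/[D,L]$ by $l\mapsto u_glu_g^{-1}$; the twisting disappears because conjugation by $D^\times$ is trivial on $L_D$. The following description of Hochschild homology is standard; see \cite{ACM} for the case $L=S$.

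\begin{lema}\label{HH}
There are natural isomorphisms, compatible with connecting maps,
$$HH_n(S,L)\cong\Tor_n^S(B,L_B),\qquad HH_n(A,L)\cong H_n(G,L_D).$$
In particular, $HH_d(A,L)\cong(L_D)^G$.
\end{lema}

\begin{proof}
The functors $L\mapsto L_B$ and $L\mapsto L_D$ are exact, since $B\otimes B$ and $D\otimes D$ are von Neumann regular. The two sides of each formula agree for $n=0$, so it suffices to see that the right hand sides vanish on free bimodules for $n>0$.

The module $(S\otimes S)_B$ consists of the locally constant compactly supported functions on $\{(a,b)\in\HG^2:r(a)=s(b)\}$, with $h(a,b)=(ha,bh^{-1})$. The substitution $(a,b)\mapsto(a,(ba)^{-1})$ identifies it with $S\otimes_BS$, where $S$ acts on the first factor only. This is a flat $S$-module. As to $(A\otimes A)_D$, it is the direct sum of the spaces $(Du_g\otimes Du_h)_D$, which $G$ permutes freely, so it is a free $kG$-module. The last assertion is read off from the Koszul complex of $G$.
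\end{proof}

For a left module $N$ and a right module $N'$ over a $k$-algebra $T$, one has $\Tor_n^T(N',N)=HH_n(T,N\otimes N')$. Hence
\begin{equation}\label{tor}
\Tor_d^A(N',N)\cong(N\otimes_DN')^G.
\end{equation}
An invariant tensor forces finite rank:

\begin{lema}\label{rank}
Let $F\supseteq k$ be a field, $N$ a left and $N'$ a right $S\otimes F$-module, and let $0\ne\xi\in(N\otimes_{B\otimes F}N')^{\HG}$. If $N$ is simple, then it is free of finite rank over $C(Y,F)$. If both modules are simple, they have finite bases $(n_j)$ and $(n'_j)$ over $C(Y,F)$ with $\xi=\sum n_j\otimes n'_j$. The same holds with $A,D,G,X$ in place of $S,B,\HG,Y$.
\end{lema}

\begin{proof}
Let $\ell$ be the least rank of the tensors $\xi_y\in N_y\otimes_FN'_y$. The set where the rank is at most $\ell$ is open, invariant and non-empty, so it is $Y$. Thus the rank is constant, and $\ell\ge1$. Gluing over a finite clopen partition we obtain $\xi=\sum_{j=1}^\ell n_j\otimes n'_j$, where the germs of the $n_j$, as well as those of the $n'_j$, are linearly independent at every point.

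So the $n_j$ freely generate a $C(Y,F)$-submodule $N_0$ of $N$. Its stalk at $y$ is the least subspace $W\subseteq N_y$ with $\xi_y\in W\otimes_FN'_y$. Since $\xi$ is invariant, the arrows of $\HG$ preserve these subspaces, and $N_0$ is an $S\otimes F$-submodule. It equals $N$ if $N$ is simple. The arguments for $N'$ and for $A$ are the same.
\end{proof}

\section{Morita contexts and derivations}\label{sec:der}

From here until Theorem~\ref{main} we fix an invertible $S$-$A$-bimodule $P$ on which $k$ acts centrally, with inverse $Q$. The functor $L\mapsto Q\otimes_SL\otimes_SP$ is an equivalence of bimodule categories, and it preserves Hochschild homology and its connecting maps. Put
$$M=Q\otimes_SB,\qquad M'=B\otimes_SP.$$
These are simple $A$-modules, left and right respectively.

\begin{prop}\label{bundle}
The module $M$ is free of finite rank over $D$ and finitely presented over $A$.
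\end{prop}

\begin{proof}
By \eqref{free} we have $A_D=D$, so $HH_d(A,A)=D^G=k$. Therefore $\Tor_d^S(B,S_B)=HH_d(S,S)\ne0$. Inversion in $\HG$ gives an anti-automorphism of $S$ which interchanges the two module structures on $B$. Hence $\Tor_d^S(N',B)\ne0$ for some right $S$-module $N'$, that is, $\Tor_d^A(N'\otimes_SP,M)\ne0$. By \eqref{tor} and Lemma~\ref{rank}, $M$ has a finite basis $(m_j)$ over $D$. The relations which express the $u_gm_j$ in this basis, for $g=t_1^{\pm1},\dots,t_d^{\pm1}$, present $M$ over $A$.
\end{proof}

We recall some facts about a $k$-linear derivation $\delta$ of an algebra $T$. It defines an extension of bimodules
$$0\to T\e\to E_\delta\to T\to0,$$
where $E_\delta=T\oplus T\e$ has the usual right action and the left action
$$a(x+y\e)=ax+(ay+\delta(a)x)\e.$$
Every extension of the bimodule $T$ by itself is of this form, and $E_\delta$ splits exactly when $\delta$ is inner. A \emph{$\delta$-connection} on a left module $N$ is a $k$-linear map $\nabla:N\to N$ with $\nabla(an)=\delta(a)n+a\nabla(n)$. One exists exactly when $E_\delta\otimes_TN$ splits. We denote by $\iota_\delta:HH_n(T,T)\to HH_{n-1}(T,T)$ the connecting map of $E_\delta$. On Hochschild cycles it is given by
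\begin{equation}\label{iota}
\sum a_0\otimes\dots\otimes a_n\ \longmapsto\ (-1)^n\sum\delta(a_n)a_0\otimes a_1\otimes\dots\otimes a_{n-1}.
\end{equation}

Call derivations $\delta$ of $S$ and $\delta'$ of $A$ \emph{linked} if their extensions correspond under the Morita equivalence. Written out, this means that there is a $k$-linear map $\nabla:P\to P$ with
\begin{equation}\label{linked}
\nabla(bpa)=\delta(b)pa+b\nabla(p)a+bp\,\delta'(a)\qquad(b\in S,\ p\in P,\ a\in A).
\end{equation}
Every derivation of either algebra is linked to one of the other, and the linked pairs form a vector space. For such a pair $\iota_\delta$ corresponds to $\iota_{\delta'}$, and a left $S$-module $N$ has a $\delta$-connection exactly when $Q\otimes_SN$ has a $\delta'$-connection.

A derivation is \emph{locally inner} if on each finite set it agrees with an inner derivation $\ad a=[a,\,\cdot\,]$.

\begin{lema}\label{locinner}
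Let $\lambda$ be a locally inner derivation of $A$. Then $\iota_\lambda=0$ and, for any commutative $k$-algebra $R$, every finitely presented $A\otimes R$-module has an $R$-linear $\lambda$-connection.
\end{lema}

\begin{proof}
The first assertion follows from \eqref{iota}, which involves finitely many values of the derivation. For the second, choose $a$ such that $\lambda-\ad a$ annihilates all elements of $A$ occurring in a finite presentation. Then $(\lambda-\ad a)\otimes1$, applied coordinatewise to the free module, descends to the quotient. Adding multiplication by $a$ gives a $\lambda$-connection.
\end{proof}

\begin{lema}\label{detect}
A derivation $\delta$ of $A$ for which $M$ has a $\delta$-connection is locally inner.
\end{lema}

\begin{proof}
Let $\delta^g$ be the homogeneous component of $\delta$ of degree $g$. It is a derivation, and each element of $A$ is annihilated by all but finitely many $\delta^g$.

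Let $g\ne1$ and write $\delta^g(f)=\phi(f)u_g$ for $f\in D$. From $\delta^g(ff')=\delta^g(f'f)$ we get
$$\phi(f)(\theta_g(f')-f')=\phi(f')(\theta_g(f)-f).$$
By \eqref{free} there is $a\in D$ with $\phi(f)=a(\theta_g(f)-f)$ for all $f$, so that $\delta^g-\ad(au_g)$ vanishes on $D$. If this derivation sends $u_h$ to $bu_{gh}$, $b\in D$, then applying it to $u_hf=\theta_h(f)u_h$ gives $b(\theta_{gh}(f)-\theta_h(f))=0$ for all $f$. Hence $b=0$, and $\delta^g$ is inner.

It follows that $\delta-\delta^1$ is locally inner. By Proposition~\ref{bundle} and Lemma~\ref{locinner}, $M$ then has a $\delta^1$-connection $\nabla$. Since $D$ is commutative and spanned by idempotents, $\delta^1$ vanishes on $D$, and $\nabla$ is $D$-linear. Writing $\delta^1(u_h)=b_hu_h$ with $b_h\in D$, we have $\nabla-u_h\nabla u_h^{-1}=b_h$ on $M$. Taking traces over $D$ gives
$$\tr\nabla-\theta_h(\tr\nabla)=\ell\,b_h,$$
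where $\ell$ is the rank of $M$. Thus $\delta^1=\ad(\ell^{-1}\tr\nabla)$ is inner too.
\end{proof}

The grading of $A$ gives the derivations $\delta_i(fu_g)=g_ifu_g$, $1\le i\le d$. By a \emph{cocycle} on $\HG$ we mean a locally constant homomorphism into a group. A cocycle $c:\HG\to(k,+)$ gives the derivation $\delta_c$ of $S$ which multiplies a function pointwise by $c$. It vanishes on $B$.

\begin{prop}\label{cocycles}
There are cocycles $c_1,\dots,c_d:\HG\to k$ and locally inner derivations $\lambda_1,\dots,\lambda_d$ of $A$ such that $\delta_{c_i}$ is linked to $\delta_i+\lambda_i$.
\end{prop}

\begin{proof}
Let $\delta$ be a derivation of $S$ linked to $\delta_i$. The extension $E_\delta\otimes_SB$ of $B$ by $B$ splits over the algebra $B$. With respect to a splitting, an arrow $h$ acts on the stalks by $x+y\e\mapsto x+(y+c_i(h)x)\e$, and $c_i$ is a cocycle. So $E_\delta\otimes_SB$ and $E_{\delta_{c_i}}\otimes_SB$ have the same class in $\Ext_S^1(B,B)$, and $B$ has a $(\delta_{c_i}-\delta)$-connection. If $\lambda_i$ is a derivation of $A$ linked to $\delta_{c_i}-\delta$, then $M$ has a $\lambda_i$-connection, and Lemma~\ref{detect} applies.
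\end{proof}

\section{Constructing a fundamental class}\label{sec:fund}

Since $\HG$ is Hausdorff, $S=B\oplus C$ with $C=C_c(\HG\setminus Y,k)$. Both summands are $B$-bimodules stable under the maps $l\mapsto1_Vl1_{V^{-1}}$. Hence
\begin{equation}\label{split}
HH_n(S,S)=\Tor_n^S(B,B)\oplus\Tor_n^S(B,C_B).
\end{equation}
We know that $HH_d(S,S)=k$, and we have to show that it is the first summand which is non-zero. We begin in degree zero.

\begin{lema}\label{trace}
The class of $1_A$ in $HH_0(A,A)\cong HH_0(S,S)$ has a non-zero component in $\Tor_0^S(B,B)$.
\end{lema}

\begin{proof}
First we produce an invariant measure on $Y$. Fix $x\in X$, and let $k_x$ be the $D$-module given by evaluation at $x$. The module $W=A\otimes_Dk_x$ has a basis indexed by $G$. Let $W_l$ be the span of the basis vectors with all $|g_i|\le l$. For a matrix $a$ over $A$ with $n$ columns put
$$\rk a=\lim_{l\to\omega}\frac{\dim_k aW_l^{\,n}}{(2l+1)^d},$$
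where $\omega$ is a free ultrafilter. Each element of $A$ maps $W_l$ into $W_{l+l_0}$, with $l_0$ independent of $l$. It follows that $\rk(ab)\le\min(\rk a,\rk b)$. Moreover, $\rk$ is additive on block diagonal sums. So it induces an additive non-negative function $\dim$ on the finitely generated projective right $A$-modules, with $\dim A=1$.

Put $\nu(U)=\dim(1_UP)$ for clopen $U\subseteq Y$. This extends to a finite Borel measure. It is invariant because $1_{s(V)}P\cong1_{r(V)}P$, and non-zero because $P_A$ is a generator. By minimality it has full support.

Now write $1_A=\sum q_jp_j$ in the Morita context. The matrix $e=(p_iq_j)$ is a non-zero idempotent over $S$, and the class of $1_A$ corresponds to that of $\tr e$. If the lemma were false, the restriction of $\tr e$ to $Y$ would be a linear combination of functions $1_{r(V)}-1_{s(V)}$. This relation and the matrix $e$ involve finitely many scalars, and the field which they generate embeds in $\Cc$. We would thus obtain a non-zero idempotent matrix $e$ over $\Cc\HG$ with $\int_Y\tr e\,d\nu=0$.

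This contradicts Kaplansky's positivity argument. Indeed, $a\mapsto\int_Ya\,d\nu$ extends to a faithful trace on the reduced $C^*$-algebra of $\HG$, and $e$ is similar to a non-zero projection over this $C^*$-algebra.
\end{proof}

\begin{prop}\label{fund}
$\Tor_d^S(B,B)\ne0$.
\end{prop}

\begin{proof}
We have $(E_{\delta_i})_D=D\oplus D\e$. It contains the $G$-submodule $k\oplus k\e$, on which $g$ acts by $x+y\e\mapsto x+(y+g_ix)\e$. The Koszul complex identifies $H_*(G,k)$ with the exterior algebra of $k^d$, and the connecting map of this subextension with the contraction by the $i$-th coordinate. Consequently $\iota_{\delta_1}\cdots\iota_{\delta_d}$ maps a generator of $HH_d(A,A)$ to the class of $1_A$. By Proposition~\ref{cocycles} and Lemma~\ref{locinner}, the corresponding element of $HH_0(S,S)$ lies in
$$\iota_{\delta_{c_1}}\cdots\iota_{\delta_{c_d}}\,HH_d(S,S).$$

For any cocycle $c:\HG\to k$, the function $\delta_c(1_V)$ is supported on $V$. Hence the $S$-module $(E_{\delta_c})_B$ is the direct sum of $B\oplus B\e$ and $C_B\oplus C_B\e$, and $\iota_{\delta_c}$ preserves the decomposition \eqref{split}. If $\Tor_d^S(B,B)$ were zero, the class of $1_A$ would therefore lie in $\Tor_0^S(B,C_B)$, contrary to Lemma~\ref{trace}.
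\end{proof}

\begin{cor}\label{duality}
We have $(M\otimes_DM')^G\cong k$ and, naturally in the $S$-bimodule $L$,
$$(L_B)^{\HG}\cong\big((Q\otimes_SL\otimes_SP)_D\big)^G.$$
\end{cor}

\begin{proof}
By \eqref{tor} and Proposition~\ref{fund} there is $0\ne\xi\in(M\otimes_DM')^G$, and by Lemma~\ref{rank} we have $\xi=\sum m_j\otimes m'_j$ for bases of $M$ and $M'$. So for any left $A$-module $W$ the map $\phi\mapsto(\phi\otimes1)\xi$ is a bijection $\Hom_D(M,W)\to W\otimes_DM'$. It is $G$-equivariant, where $g$ acts on $\phi$ by conjugation with $u_g$. Taking invariants gives $\Hom_A(M,W)\cong\Tor_d^A(M',W)$.

For $W=M$ this is the first assertion. Transported to $S$, it gives a natural isomorphism $N^{\HG}\cong\Tor_d^S(B,N)$. By Lemma~\ref{HH}, both sides of the displayed formula are now $HH_d(S,L)$.
\end{proof}

\section{Constructing a cocycle with values in $G$}\label{sec:cocycle}

Let $R=kG$, with field of fractions $K$. Define $A\otimes R$-modules $\widetilde M=M\otimes R$ and $\widetilde M'=M'\otimes R$ by
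$$fu_g(m\otimes z)=fu_gm\otimes gz,\qquad(m'\otimes z)fu_g=m'fu_g\otimes gz,$$
and let
$$N=P\otimes_A\widetilde M,\qquad N'=\widetilde M'\otimes_AQ$$
be the corresponding $S\otimes R$-modules. They are projective over $R$. The map $u_g\otimes m\mapsto u_gm\otimes g$ is an isomorphism $A\otimes_DM\to\widetilde M$, so $N$ is also finitely generated and projective over $S$. For a commutative $R$-algebra $F$ write $N_F=N\otimes_RF$ and $N'_F=N'\otimes_RF$.

The module $\widetilde M$ is the scalar extension of $M$ twisted by the automorphism $fu_g\otimes z\mapsto fu_g\otimes gz$ of $A\otimes R$. In particular it is finitely presented over $A\otimes R$. For the same reason, if $F$ is a field, the simplicity of $C(Y,F)$ implies that $N_F$ and $N'_F$ are simple $S\otimes F$-modules.

Apply Corollary~\ref{duality} to $L=N_F\otimes_FN'_F$, where $F=R$ or $K$. Here $(Q\otimes_SL\otimes_SP)_D=(M\otimes_DM')\otimes F$, and $G$ acts trivially on the last factor. We obtain isomorphisms of $F$-modules
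\begin{equation}\label{inv}
(N_F\otimes_{B\otimes F}N'_F)^{\HG}\cong F\qquad(F=R\text{ or }K).
\end{equation}
By Lemma~\ref{rank}, $N_K$ and $N'_K$ are free over $C(Y,K)$, of the same finite rank.

\begin{prop}\label{rankone}
The rank of $N_K$ over $C(Y,K)$ is one.
\end{prop}

\begin{proof}
Let $\partial_i$ be the derivation of $R$ and $K$ with $\partial_i(g)=g_ig$. The map $1\otimes\partial_i$ is a $\delta_i$-connection on $\widetilde M$. Add to it an $R$-linear $\lambda_i$-connection, which exists by Lemma~\ref{locinner}, and call the sum $\widetilde\nabla_i$. Let $\nabla$ be as in \eqref{linked} for the pair $\delta_{c_i}$, $\delta_i+\lambda_i$. Then $\nabla_i=\nabla\otimes1+1\otimes\widetilde\nabla_i$ is a well-defined operator on $N$, and
\begin{equation}\label{conn}
\nabla_i(bnz)=\delta_{c_i}(b)nz+b\nabla_i(n)z+bn\,\partial_i(z)\qquad(b\in S,\ n\in N,\ z\in R).
\end{equation}
It is $B$-linear, and it extends to $N_K\supseteq N$ by the same rule.

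The augmentation $R\to k$ gives a surjective $S$-linear map
$$\pi:N\to N\otimes_Rk=P\otimes_AM\cong B.$$
For $n\in N$ consider the formal series
$$\Phi(n)=\sum_{j_1,\dots,j_d\ge0}\pi\big(\nabla_1^{j_1}\cdots\nabla_d^{j_d}\,n\big)\,\frac{x_1^{j_1}\cdots x_d^{j_d}}{j_1!\cdots j_d!}.$$
The $\nabla_i$ are taken in the indicated order and need not commute.

We claim that the coefficients of $\Phi(n)$ span a finite dimensional subspace of $B$. Let $(n_j)$ be a basis of $N_K$ over $C(Y,K)$. Choose a finite clopen partition of $Y$ on whose members $U$ the coordinates of $n$ and of all $\nabla_i(n_j)$ are constant. By \eqref{conn}, the $K$-span $W$ of the elements $1_Un_j$ is stable under the $\nabla_i$. It contains $n$, so the coefficients of $\Phi(n)$ lie in $\pi(N\cap W)$. Since $N$ is a direct summand of a free $R$-module, elements of $N$ whose images under $\pi$ are independent over $k$ are independent over $K$: a minor of their coordinate matrix has non-zero augmentation. Hence $\dim_k\pi(N\cap W)\le\dim_KW<\infty$, as claimed.

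Thus $\Phi$ takes values in $B\otimes k[[x_1,\dots,x_d]]\subseteq C(Y,F)$, where $F$ is the field of fractions of the power series ring. Embed $K$ in $F$ by $t_i\mapsto e^{x_i}$. Let $V$ be a compact open bisection on which each $c_i$ has a constant value $c_i(V)$; the corresponding functions $1_V$ span $S$. By \eqref{conn},
$$\nabla_i(1_Vng)=1_V\big((\nabla_i+c_i(V)+g_i)n\big)g,$$
and therefore
$$\Phi(1_Vng)=e^{\sum_ic_i(V)x_i}\;e^{\sum_ig_ix_i}\;1_V\cdot\Phi(n).$$
So $\Phi$ extends to a $C(Y,F)$-linear map $N_F\to C(Y,F)$ whose kernel is an $S\otimes F$-submodule. This map is non-zero, as the constant term of $\Phi$ is $\pi$. Since $N_F$ is simple, it is injective, and passing to a stalk we see that the rank is one.
\end{proof}

\begin{prop}\label{c}
There is a cocycle $c:\HG\to G$ such that the $S\otimes R$-module $N$ is isomorphic to $C(Y,R)$, with $h\in\HG$ acting on stalks as multiplication by $c(h)$.
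\end{prop}

\begin{proof}
Identify $N_K$ and $N'_K$ with $C(Y,K)$ by means of generators $n,n'$ for which $n\otimes n'$ is invariant. The stalks $N_y$ and $N'_y$ become $R$-submodules of $K$. They are flat, being direct limits of direct summands of projective modules. So the stalk $N_y\otimes_RN'_y$ of $T=N\otimes_{B\otimes R}N'$ is torsion-free, and it is identified with the product $N_yN'_y\subseteq K$.

Now $T\subseteq C(Y,K)$, and the arrows act on the stalks of the latter module by the identity of $K$. For $z\in K$, the set $\{y:z\in T_y\}$ is therefore open and invariant. Hence $T_y$ is an $R$-module $I$ independent of $y$, and $T=C(Y,I)$. By \eqref{inv}, $I=T^{\HG}\cong R$. After rescaling $n'$ we have
$$N_yN'_y=R\qquad\text{for all } y\in Y.$$
Thus $N_y$ is an invertible fractional ideal of the factorial ring $R$, so that $N_y=Rz$ and $N'_y=Rz^{-1}$ for some $z\in K^\times$. For $y'$ near $y$ we have $z\in N_{y'}$ and $z^{-1}\in N'_{y'}$, which forces $N_{y'}=Rz$. It follows that $N$ is free of rank one over $C(Y,R)$.

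With respect to a generator, $\HG$ acts by a cocycle with values in $R^\times=k^\times\times G$, say $h\mapsto\chi(h)c(h)$. Since $N\otimes_Rk\cong B$, there is $f\in C(Y,k^\times)$ with $\chi(h)=f(r(h))f(s(h))^{-1}$. Multiplying the generator by $f$ removes $\chi$.
\end{proof}

\section{The stable rigidity of crossed products}\label{sec:stable}

Put $Z=Y\times G$. The groupoid $\HG$ acts on $Z$ by $h(s(h),g)=(r(h),c(h)g)$, and $G$ acts on the right by translations. Proposition~\ref{c} says that $N\cong C_c(Z,k)$, the stalk $N_y$ having the basis $\{y\}\times G$. As $N$ is finitely generated over $S$, there is a finite set $G_0\subseteq G$ such that $Y\times G_0$ meets every $\HG$-orbit. Let $B'$ be the algebra of $\HG$-invariant locally constant functions $Z\to k$. Each of them takes finitely many values. We write $\rho_g$ for multiplication by $g\in G$ on $N$ and on $\widetilde M$.

\begin{lema}\label{proper}
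The action of $\HG$ on $Z$ is proper and free.
\end{lema}

\begin{proof}
Being finitely generated and projective, $N$ embeds in some $S^n$. The stalk of $S^n$ at $y$ consists of the finitely supported functions $r^{-1}(y)\to k^n$. For $z=(y,g)$ let $\Omega(z)\subseteq r^{-1}(y)$ be the support of the image of the basis vector $z\in N_y$. It is non-empty, and $\Omega(hz)=h\Omega(z)$. It is contained in the support of the image of $1_{Y\times\{g\}}$. So if $z$ ranges over a compact set $Z_0$, all the $\Omega(z)$ lie in a compact set $\Omega_0$, and
$$\{h:hZ_0\cap Z_0\ne\emptyset\}\subseteq\Omega_0\Omega_0^{-1}.$$
This proves properness.

In particular, the closed set $J=\{h\in\HG\setminus Y:r(h)=s(h),\ c(h)=1\}$ is compact. Suppose that $J\ne\emptyset$. Then the closed invariant set $r(J)$ equals $Y$. Cover $J$ by finitely many compact open bisections $V_j$. One of the closed sets $r(J\cap V_j)$ has interior points, and so does $J$. This is impossible since $\HG$ is effective. Hence the action is free.
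\end{proof}

\begin{lema}\label{ends}
Let $E$ be the algebra of those $A$-endomorphisms of $\widetilde M=\bigoplus_gM\otimes g$ which preserve each summand. The isomorphism $\End_A(\widetilde M)\cong\End_S(N)$ maps $E$ onto $B'$, acting by multiplication. In particular, $M$ has rank one over $D$.
\end{lema}

\begin{proof}
Since $\widetilde M\cong A\otimes_DM$ is a finitely generated graded module,
$$\End_A(\widetilde M)=\bigoplus_{g\in G}E\rho_g,\qquad\rho_gE\rho_g^{-1}=E,\qquad E\cong\End_D(M).$$
So $E$ is a matrix algebra over $D$, and all its elements are algebraic over $k$.

On the other hand, an $S$-endomorphism of $N$ sends a basis vector $z$ of a stalk to a sum $\sum_gf_g(zg)\,zg$, where the functions $f_g:Z\to k$ are locally constant and $\HG$-invariant. Only finitely many $g$ occur for $z\in Y\times G_0$, hence for $z\in Z$. Thus
$$\End_S(N)=\bigoplus_{g\in G}B'\rho_g.$$

Suppose that some $a=\sum f_g\rho_g\in E$ is not in $B'$. Choose a group ordering of $G$ for which the largest $g$ with $f_g\ne0$ is greater than $1$, and fix this $g$. By minimality of $\HG$, the $G$-translates of the support of $f_g$ cover $Z$. Finitely many of them cover $Y\times G_0$, and hence $Z$. As $k$ is infinite and $f_g$ takes finitely many values, some linear combination of translates of $f_g$ vanishes nowhere. The corresponding linear combination $a'$ of the conjugates $\rho_ha\rho_h^{-1}$, $h\in G$, belongs to $E$. It has leading degree $g$ and an invertible leading coefficient. Then $(a')^n$ has leading degree $g^n$, so $a'$ is not algebraic, a contradiction.

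Hence $E\subseteq B'$, and comparison of the two direct sums gives $E=B'$. Finally, $\End_D(M)$ is commutative, so the rank of $M$ is one.
\end{proof}

Recall that an \emph{equivalence} between $\HG$ and $\G$ is a locally compact Hausdorff space $Z$ with commuting free and proper actions, of $\HG$ on the left and of $\G$ on the right, whose anchor maps induce homeomorphisms $Z/\G\cong Y$ and $\HG\backslash Z\cong X$ \cite{MRW}. In this case $C_c(Z,k)$ gives a Morita equivalence between $k\HG$ and $k\G$ \cite{CS}. For rings with local units, Morita equivalence is meant as in \cite{AM}. We now drop the standing assumptions on $\HG$.

\begin{teo}\label{main}
Let $k$ be a field of characteristic zero, and let $A=C(X,k)\rtimes_\Theta\Zz^d$ be a twisted crossed product over a free minimal action on the Cantor set, with transformation groupoid $\G$. For an ample Hausdorff groupoid $\HG$, the rings $k\HG$ and $A$ are Morita equivalent if and only if the following two conditions hold:
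\begin{enumerate}
\item[(i)] the twisting $w$ is a coboundary;
\item[(ii)] $\HG$ is equivalent to $\G$.
\end{enumerate}
Moreover, if $\HG$ has compact unit space, then every invertible $k$-central $k\HG$-$A$-bimodule is isomorphic to $C_c(Z,k)$ for some equivalence $Z$, where $A$ is identified with $k\G$ by a suitable trivialization of $w$.
\end{teo}

\begin{proof}
If (i) holds, then $A\cong k\G$, so the ``if'' part follows from \cite{CS}.

Conversely, if $k\HG$ is Morita equivalent to $A$, then it is simple, and $\HG$ is minimal and effective. The restriction of $\HG$ to a non-empty compact open set of units is equivalent to $\HG$, so we may assume that $Y$ is compact. Let $P$ be an invertible $S$-$A$-bimodule. It induces an isomorphism between the centres, that is, an automorphism of $k$. The automorphisms of $k$ act on $S$ through the values of functions, and after twisting $P$ by one of them we may assume that $P$ is $k$-central. All the preceding results now apply.

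By Lemma~\ref{ends}, $M$ is freely generated over $D$ by an element $m$. Write $u_gm=a_gm$ with $a_g\in D^\times$, and put $v_g=a_g^{-1}u_g$. The $v_g$ fix $m$, and so $v_gv_h=v_{gh}$. This proves (i) and identifies $A=\bigoplus Dv_g$ with $k\G$.

The map $a\mapsto a(m\otimes1)$ is an isomorphism $A\to\widetilde M$. It turns right multiplication by $v_g$ into $\rho_g$, and the right multiplications by elements of $D$ into $E$. Consequently
$$P\cong P\otimes_A\widetilde M=N\cong C_c(Z,k),$$
where $v_g$ acts by translation and, by Lemma~\ref{ends}, $D$ acts through an isomorphism $D\to B'$. This isomorphism has the form $f\mapsto f\circ p$ for a continuous $\HG$-invariant map $p:Z\to X$. The relation $v_gf=\theta_g(f)v_g$ gives $p(zg)=g^{-1}p(z)$. So the action of $G$ on $Z$ is a right action of $\G$ with anchor $p$. It is free and proper, with quotient $Y$.

By Lemma~\ref{proper}, the space $\HG\backslash Z$ is Hausdorff and $Z\to\HG\backslash Z$ is a local homeomorphism. Hence $\HG\backslash Z$ is a compact totally disconnected space. Its algebra of locally constant functions is $B'$, so by Stone duality $p$ induces a homeomorphism $\HG\backslash Z\to X$. Thus $Z$ is an equivalence.
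\end{proof}

Let a group $H$ act partially on a locally compact totally disconnected Hausdorff space $Y$. The partial crossed product $C_c(Y,k)\rtimes H$ is the algebra of the transformation groupoid, which is ample and Hausdorff (see \cite{BG}). If $Y$ is $\sigma$-compact, this algebra has a countable set of orthogonal local units. By \cite[Corollary 8.4]{DES}, two such rings are Morita equivalent exactly when their rings $\FMat_\Nn$ of $\Nn\times\Nn$-matrices with finitely many non-zero entries are isomorphic. So we have:

\begin{cor}\label{partial}
Let $A$ be as in Theorem~\ref{main}, and let any group $H$ act partially on a $\sigma$-compact space $Y$ as above. Then
$$\FMat_\Nn\big(C_c(Y,k)\rtimes H\big)\cong\FMat_\Nn(A)$$
if and only if $w$ is a coboundary and the two transformation groupoids are equivalent. \qed
\end{cor}

\section{Isomorphisms of crossed products}\label{sec:iso}

In view of Theorem~\ref{main} we now take $w=1$, so that $A=k\G$. We shall use the following consequence of known results.

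\begin{lema}\label{equidec}
Let $U_1,\dots,U_n\subseteq X$ be clopen sets with $\bigoplus_j1_{U_j}A\cong A$ as right $A$-modules. Then there are finite clopen partitions $U_j=\bigsqcup_gU_{j,g}$ such that the sets $g^{-1}U_{j,g}$ partition $X$.
\end{lema}

\begin{proof}
For an automorphism $\sigma$ of a ring $T$, homotopy $K$-theory has the exact sequence \cite[Theorems 7.4.1 and 8.2.1]{CT}
$$KH_i(T)\xrightarrow{\,1-\sigma\,}KH_i(T)\to KH_i(T\rtimes_\sigma\Zz)\to KH_{i-1}(T).$$
As $D$ is a direct limit of finite products of fields, $KH_0(D)=C(X,\Zz)$ and $KH_i(D)=0$ for $i<0$. Applying the sequence $d$ times we get $KH_0(A)=H_0(G,C(X,\Zz))$. Hence $\sum_j1_{U_j}$ and $1_X$ have the same class in the latter group.

By \cite[Lemma 6.3]{Ma}, $\G$ is almost finite, and so is its product with the full equivalence relation on $\{1,\dots,n\}$. In an almost finite groupoid, two clopen sets which meet every orbit and have the same class in $H_0$ are the source and the range of a compact open bisection \cite[Theorem 6.12]{Ma}. It remains to apply this to $\bigsqcup_jU_j\times\{j\}$ and $X\times\{1\}$.
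\end{proof}

A $1$-cocycle $g\mapsto a_g\in D^\times$ defines the automorphism $fu_g\mapsto fa_gu_g$ of $A$, which we call a \emph{cocycle automorphism}. An isomorphism of topological groupoids $\alpha:\G\to\HG$ induces $\alpha_*:k\G\to k\HG$.

\begin{teo}\label{iso}
Let $A=C(X,k)\rtimes\Zz^d$, where the action is free and minimal and $k$ has characteristic zero. Let $\HG$ be an ample Hausdorff groupoid with unit space $Y$, and $\varphi:A\to k\HG$ an isomorphism of $k$-algebras. Then there are a unit $u\in k\HG$, an isomorphism $\alpha:\G\to\HG$ and a cocycle automorphism $\beta$ such that
$$\varphi(a)=u\,\alpha_*(\beta(a))\,u^{-1}\qquad\text{for all } a\in A.$$
In particular, $\varphi(C(X,k))=u\,C(Y,k)\,u^{-1}$.
\end{teo}

\begin{proof}
Since $S=k\HG$ is unital, $Y$ is compact. Apply Theorem~\ref{main} to the bimodule $S$, with $A$ acting on the right through $\varphi$. We obtain a cocycle automorphism $\beta$, an equivalence $Z=Y\times G$ with anchor $p:Z\to X$, and an element $\eta\in C_c(Z,k)$ which is a free generator on both sides and satisfies $\varphi(a)\eta=\eta\,\beta(a)$.

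Partition $Y\times\{1\}$ into clopen sets $Z_j$ on which the local homeomorphism $p$ is injective, and put $U_j=p(Z_j)$. As right modules,
$$A\cong C_c(Z,k)=\bigoplus_jC_c(Z_jG,k)\cong\bigoplus_j1_{U_j}A.$$
With the notation of Lemma~\ref{equidec}, the compact open set
$$\Delta=\bigsqcup_{j,g}\big(Z_j\cap p^{-1}(U_{j,g})\big)g$$
is mapped bijectively onto both $Y$ and $X$.

For $h\in\HG$ let $z,z'\in\Delta$ be the points over $s(h)$ and $r(h)$, and write $hz=z'g$ with $g\in G$. Sending $h$ to the arrow of $\G$ from $p(z)$ to $gp(z)=p(z')$ defines an isomorphism $\HG\to\G$, because $Z$ is an equivalence. Its inverse $\alpha$ satisfies $\alpha_*(a)1_\Delta=1_\Delta a$. Moreover, $1_\Delta$ is a free generator of the left $S$-module $C_c(Z,k)$, so $\eta=u1_\Delta$ for a unit $u$. Therefore
$$\varphi(a)u1_\Delta=u1_\Delta\beta(a)=u\,\alpha_*(\beta(a))1_\Delta,$$
and the formula follows.
\end{proof}

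A ring isomorphism $A\to k\HG$ becomes $k$-linear after an automorphism of $k$ is applied to the values of functions. So the last assertion of the theorem holds for ring isomorphisms too.

\begin{cor}\label{flip}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item[(i)] Two free minimal actions of finitely generated free abelian groups on the Cantor set have isomorphic crossed products over $k$ exactly when they are continuously orbit equivalent.
\item[(ii)] For minimal homeomorphisms $\sigma$ and $\tau$ of the Cantor set $X$, the rings $C(X,k)\rtimes_\sigma\Zz$ and $C(X,k)\rtimes_\tau\Zz$ are isomorphic exactly when $\sigma$ is conjugate to $\tau$ or to $\tau^{-1}$.
\item[(iii)] The rings in {\rm(ii)} are Morita equivalent exactly when $\sigma$ and $\tau$ have flip conjugate first return maps on some non-empty clopen sets.
\end{enumerate}
\end{cor}

\begin{proof}
For free actions, isomorphism of the transformation groupoids is the same as continuous orbit equivalence \cite{Li}. For minimal homeomorphisms this is flip conjugacy, by Boyle's theorem \cite{BT}. So (i) and (ii) follow from Theorem~\ref{iso}. An equivalence of groupoids contains a non-empty compact open set on which both anchors are injective, and this set identifies the restrictions of the groupoids to two clopen sets. These restrictions are the groupoids of the first return maps, and they are equivalent to the original groupoids. Hence (iii) follows from Theorem~\ref{main}.
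\end{proof}

In particular, topological entropy is an invariant of the ring $C(X,k)\rtimes\Zz$. By \cite{BH} and \cite{GPS}, the Bunce--Deddens $C^*$-algebra of the dyadic odometer thus contains a continuum of pairwise non-isomorphic dense subalgebras of the form $C(X,\Cc)\rtimes\Zz$.

\section{Examples with twistings and with metabelian groups}\label{sec:ex}

\begin{ex}
Let $d\ge2$, and let $w$ be a scalar cocycle with $u_{t_1}u_{t_2}=2u_{t_2}u_{t_1}$. If $w$ were a coboundary, there would be $a,b\in D^\times$ with
$$2=a\,\theta_{t_1}(a)^{-1}\,b\,\theta_{t_2}(b)^{-1}.$$
Embed the field generated by the values of $a$ and $b$ in $\Cc$, take logarithms of absolute values, and integrate against an invariant probability measure. This gives $\log2=0$. So $w$ is not a coboundary, and by Theorem~\ref{main} the simple graded algebra $A$ is not Morita equivalent to $k\HG$ for any ample Hausdorff groupoid $\HG$.
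\end{ex}

\begin{ex}
An arbitrary twisting cannot be allowed on the side of $\HG$. Let $X_0$ be the group of $3$-adic integers, and let $\Zz$ act on $X=X_0\times\Zz/2\Zz$ by adding $(1,1)$. If $v$ is the non-trivial character of $\Zz/2\Zz$, then $D=C(X_0,k)\oplus C(X_0,k)v$ and $u_{t_1}v=-vu_{t_1}$. So $D\rtimes\Zz$ is also a twisted crossed product of $C(X_0,k)$ by $\Zz\times\Zz/2\Zz$, where the second factor acts trivially. The groupoid of this action has non-trivial isotropy and is not equivalent to $\G$.
\end{ex}

The last example adapts the use of Pontryagin duality by which Ozawa and Popa \cite{OP} exhibit two Cartan subalgebras in one von Neumann algebra.

\begin{ex}
There are free minimal actions of two countable metabelian groups on the Cantor set whose crossed products over $k$ are isomorphic, whereas their groupoids are not equivalent.

Let $V$ and $W$ be the subgroups of $(\Zz/2\Zz)^{\Zz}$ formed by the finitely supported and by the periodic sequences. The pairing $\langle v,w\rangle=(-1)^{\sum v_nw_n}$ is shift invariant and non-degenerate on both sides. It embeds $V$ densely in the Cantor group $\widehat W$, and $W$ densely in $\widehat V$. Take any minimal action of $\Zz$ on a Cantor set $X_0$. Let $V\rtimes\Zz$ act on $\widehat W\times X_0$, with $V$ translating the first coordinate and $\Zz$ acting diagonally. Let $W\rtimes\Zz$ act on $\widehat V\times X_0$ in the same way. Both actions are free and minimal.

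We have $C(\widehat W,k)=kW$ and $C(\widehat V,k)=kV$. Hence both crossed products are isomorphic to $(T\otimes C(X_0,k))\rtimes\Zz$, where $T$ is generated by $kV$ and $kW$ subject to $vw=\langle v,w\rangle wv$. The group $V\rtimes\Zz$ is finitely generated. The group $W\rtimes\Zz$ is not, since finitely many periodic sequences have a common period. So the first groupoid is generated by a compact set and the second is not. For groupoids with compact unit spaces this property is preserved by equivalence.
\end{ex}

\end{document}
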